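\documentclass[12pt,oneside]{amsart}
\usepackage{geometry}
\usepackage{amssymb}
\usepackage{mathtools}
\usepackage[colorlinks=true,urlcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{remark}{Remark}

\newcommand{\GL}{\mathrm{GL}}
\newcommand{\AQ}{\mathbb{A}_{\mathbb{Q}}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\Kl}{\operatorname{Kl}}
\newcommand{\sums}{\sideset{}{^*}\sum}

\title{Determination of $\GL_4(\AQ)$ cusp forms by twisted central values}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a unitary cuspidal automorphic representation $\pi$ of $\GL_4(\AQ)$ is determined by the central values $L(\frac12,\pi\otimes\chi)$ of its Dirichlet twists, even if these are known only up to a common factor and a bounded error. Determination by Dirichlet twists was previously known in degrees two and three.

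More generally, the twisted central values of finitely many distinct cusp forms of degree at most four are linearly independent already over the characters of a single modulus, for almost all odd squarefree moduli coprime to the conductors. As a consequence, an abelian surface over $\mathbb{Q}$ whose $L$-function is cuspidal automorphic is determined up to isogeny by its twisted central values.
\end{abstract}
\maketitle

All $L$-functions in this paper are taken without their archimedean factors, and the automorphic ones have central point $\frac12$. Our main theorem is the following.

\begin{theorem}\label{thm:det}
Let $\pi_1,\pi_2$ be unitary cuspidal automorphic representations of $\GL_4(\AQ)$. Let $f\geq1$ be an integer and let $\kappa\in\mathbb{C}$. Suppose that
$$
L(\tfrac12,\pi_1\otimes\chi)-\kappa L(\tfrac12,\pi_2\otimes\chi)
$$
vanishes, or merely stays bounded, as $\chi$ runs over the primitive even (resp.\ odd) Dirichlet characters of conductor coprime to $f$. Then $\pi_1\simeq\pi_2$ and $\kappa=1$.
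\end{theorem}

We assume neither the Ramanujan conjecture nor self-duality, and the conductors and archimedean components are arbitrary. We do not normalize central characters. Replacing $\pi_j$ by $\pi_j\otimes|\det|^{it}$ therefore gives the same theorem at any point of the critical line.

The problem of recovering a cusp form from its twisted central values goes back to Luo and Ramakrishnan \cite{LR97}, who solved it for holomorphic newforms. On $\GL_3$, Chinta and Diaconu \cite{CD05} treated self-dual forms using quadratic twists, and Munshi and Sengupta \cite{MS15} treated Hecke--Maass forms using all primitive twists. The results for quadratic twists were extended by Kuan--Lesesvre \cite{KL20} and Hua--Huang \cite{HH22}. As far as we know, no determination theorem by Dirichlet twists was available for $\GL_4$.

Any such theorem contains a non-vanishing theorem, as one sees by taking $\kappa=0$. Non-vanishing of twisted central values is due to Luo \cite{Luo05} on $\GL_3$ and to Radziwi\l\l\ and Yang \cite{RY23} on $\GL_4$. For the product of a $\GL_3$ and a $\GL_1$ $L$-function see Li--Li--Lin \cite{LLL26}. For general cusp forms of degree five or more even non-vanishing is open, and we prove nothing in that range.

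\subsection{Applications}

Call an abelian surface $A/\mathbb{Q}$ \emph{cuspidal} if $L(s,A)=L(s-\frac12,\pi)$ for a unitary cuspidal automorphic representation $\pi$ of $\GL_4(\AQ)$. By Faltings' theorem \cite{Fal83}, $\pi$ determines the isogeny class of $A$. Theorem \ref{thm:det} therefore gives the following.

\begin{corollary}\label{cor:ab}
Let $A_1,A_2$ be cuspidal abelian surfaces over $\mathbb{Q}$. Suppose that for some $\kappa\in\mathbb{C}$ and $f\geq1$ we have $L(1,A_1,\chi)=\kappa L(1,A_2,\chi)+O(1)$ for all primitive even (resp.\ odd) $\chi$ of conductor coprime to $f$. Then $A_1$ and $A_2$ are isogenous over $\mathbb{Q}$.
\end{corollary}

Large families of cuspidal surfaces are provided by \cite{BCGP25}. Further examples come from elliptic curves $E$ over a real quadratic field $F$ that are not $F$-isogenous to their Galois conjugate, since the Weil restriction of such a curve is cuspidal by \cite{FLS15} and \cite{AC89}. Among these curves over $F$, the values $L(1,E/F,\chi\circ N_{F/\mathbb{Q}})$ thus determine $E$ up to isogeny and conjugation. Only characters coming from $\mathbb{Q}$ are needed.

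By the transfer in \cite{PSS14}, Theorem \ref{thm:det} also applies to Siegel cuspidal eigenforms for $\mathrm{Sp}_4(\mathbb{Z})$ that are not Saito--Kurokawa lifts. Two of these have the same normalized Hecke eigenvalues as soon as the twisted central values of their spinor $L$-functions are proportional. Since no algebraicity is used, the theorem applies equally to representations such as the symmetric cube of a Hecke--Maass form of level one.

\subsection{Quantitative determination}

For $\eta=\pm1$ let $\mathcal{X}_q^\eta$ be the set of primitive characters $\chi$ modulo $q$ with $\chi(-1)=\eta$. Theorem \ref{thm:det} is a consequence of the following linear independence theorem.

\begin{theorem}\label{thm:ind}
Let $\pi_1,\dots,\pi_k$ be pairwise non-isomorphic unitary cuspidal automorphic representations of groups $\GL_{d_j}(\AQ)$ with $d_j\leq4$. Let $\eta=\pm1$, and let $f\geq1$ be divisible by $2$ and by the conductors of the $\pi_j$.
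\begin{enumerate}
\item Let $B>0$. For all but $o(Q)$ of the squarefree $q\leq Q$ coprime to $f$,
$$
\frac1{|\mathcal{X}_q^\eta|}\sum_{\chi\in\mathcal{X}_q^\eta}\Big|\sum_{j=1}^kz_jL(\tfrac12,\pi_j\otimes\chi)\Big|^2\geq B\sum_{j=1}^k|z_j|^2\qquad\text{for all }z\in\mathbb{C}^k.
$$
\item Fix $z\in\mathbb{C}^k\setminus\{0\}$. For large $Q$ there are $\gg Q^2/\log Q$ characters $\chi\in\mathcal{X}_q^\eta$ with $Q\leq q<2Q$ and $(q,f)=1$ such that $\sum_jz_jL(\frac12,\pi_j\otimes\chi)\neq0$.
\end{enumerate}
\end{theorem}

By part (1), the conclusion $\pi_1\simeq\pi_2$ of Theorem \ref{thm:det} still holds if $\kappa$ depends arbitrarily on the conductor of $\chi$. It is also enough to assume the hypothesis on a set of odd squarefree moduli, coprime to the conductors, of positive upper density. For $k=1$, part (2) improves the count $Q^2/\log^4Q$ of \cite{RY23}.

As in \cite{LR97} and \cite{MS15}, we recover the Hecke eigenvalues from a twisted first moment. Put $\LL=\log Q$. Let $\mathcal{Q}$ be the set of squarefree $q\in[Q,2Q)$ that have a prime factor in each of the intervals
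$$
I_1=\big[(\log\LL)^{16},\ \LL^{1/4}\big],\qquad I_2=\big[\LL^{8},\ \exp((\log\LL)^2)\big].
$$
For $2\leq R\leq R'\leq Q$, the upper bound sieve shows that $O(Q\log R/\log R')$ integers up to $2Q$ have no prime factor in $[R,R']$. Hence $\mathcal{Q}$ contains all but $o(Q)$ of the squarefree integers in $[Q,2Q)$. Let $\varphi^*(q)$ be the number of primitive characters modulo $q$.

\begin{theorem}\label{thm:main}
Let $\pi$ be a unitary cuspidal automorphic representation of $\GL_d(\AQ)$ with $d\leq4$, of conductor $N_\pi$ and with Dirichlet coefficients $\lambda_\pi(n)$. Fix $\ell\geq1$ and $\eta=\pm1$. Then
$$
\sum_{\substack{q\in\mathcal{Q}\\(q,\ell N_\pi)=1}}\Big|\sum_{\chi\in\mathcal{X}_q^\eta}\overline{\chi}(\ell)L(\tfrac12,\pi\otimes\chi)-\frac{\varphi^*(q)}2\cdot\frac{\lambda_\pi(\ell)}{\sqrt\ell}\Big|\ll\frac{Q^2}{\log\log Q}.
$$
\end{theorem}

The proof uses Luo's device \cite{Luo05} of applying the Cauchy--Schwarz inequality to the dual sum with a small factor of the modulus held fixed. Radziwi\l\l\ and Yang \cite{RY23} evaluated the moment with $\ell=1$, summed over a set of moduli of density zero, and we use three of their techniques. The first sum in the approximate functional equation is taken longer than $Q^2$ by a power of $\log Q$. Its terms are split into a sparse set and a bilinear form. The dual sum is treated with two prime factors of different sizes. The bilinear form is estimated by dispersion and the bound of Duke--Friedlander--Iwaniec \cite{DFI97}, as in Green \cite{Gre18}, Fouvry--Radziwi\l\l\ \cite{FR22} and \cite{RY23}.

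Our treatment of the dual sum is a large sieve inequality in which Deligne's theorem is applied at one prime only. It loses nothing in the number of prime factors of $q$, which is why the moduli can fill almost all squarefree integers. In the bilinear form we compute the mean value by orthogonality of primitive characters, so no Siegel--Walfisz theorem is required.

\subsection{Notation}

The parameter $Q$ is large and $\LL=\log Q$. Implied constants may depend on the representations, on the fixed data $f,\ell,b,z$, on $\varepsilon$ and on the fixed test functions. The condition $n\sim N$ stands for $N\leq n<2N$, and dyadic parameters run over powers of two. A star restricts a sum to primitive characters or to reduced residues. We write $e(x)=e^{2\pi ix}$ and $g(\chi)=q^{-1/2}\sum_{x\bmod q}\chi(x)e(x/q)$. The divisor function is $\tau(n)$. The largest and smallest prime factors of $n$ are $P^+(n)$ and $P^-(n)$, with $P^-(1)=\infty$. The $\ell^2$-norm of a sequence $\alpha$ is $\|\alpha\|$.

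A sequence $(c_q)$ is \emph{admissible} if $|c_q|\leq1$ and it is supported on squarefree $q\sim Q$. We fix a smooth function $V$ equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. We also fix a smooth $W\geq0$ supported in $[\frac12,3]$ with $W\geq1$ on $[1,2]$, and put $\widehat W(y)=\int W(x)e(-xy)\,dx$.

\section{Plan of the paper and deduction of the theorems}

We state two Propositions, one for each sum in the approximate functional equation, and deduce the three theorems from them. The later sections contain their proofs. The first Proposition concerns the dual sum and holds for arbitrary coefficients.

\begin{proposition}\label{prop:dual}
Let $d\geq2$, $M\geq1$ and $3\leq R\leq R'$, and let $b_1,b_2$ be non-zero integers. Let $(c_q)$ be admissible and supported on integers that are coprime to $b_1b_2$ and have a prime factor in $[R,R']$. Then for all complex $\beta_m$,
$$
\sum_qc_q\sums_{\chi\bmod q}g(\chi)^d\chi(b_1)\sum_{m\sim M}\beta_m\overline{\chi}(b_2m)\ll_d\|\beta\|\big(Q\sqrt{MR'}+Q^2R^{-1/4}\big).
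$$
\end{proposition}

The second Proposition produces the main term.

\begin{proposition}\label{prop:first}
Let $\pi$ be as in Theorem \ref{thm:main} and fix an integer $b\neq0$. Let $(c_q)$ be admissible and supported on integers coprime to $b$. Put $X=Q^2\LL^{1/2}$. Then
$$
\sum_qc_q\sums_{\chi\bmod q}\overline{\chi}(b)\sum_{n\geq1}\frac{\lambda_\pi(n)\chi(n)}{\sqrt n}V\Big(\frac nX\Big)=\frac{\lambda_\pi(b)}{\sqrt{|b|}}\sum_qc_q\varphi^*(q)+O(Q^2\LL^{-1/5}),
$$
where $\lambda_\pi(b)=0$ for $b<0$.
\end{proposition}

\subsection{Standard facts}

Let $\pi,\pi'$ be unitary cuspidal of degree at most $4$. The local parameters of $L(s,\pi)$ at any prime $p$ have absolute value at most $p^{1/2-1/17}$ (see \cite{LRS99,MS04}). Hence
\begin{equation}\label{eq:LRS}
|\lambda_\pi(p^\nu)|^2\leq(\nu+1)^6p^{15\nu/17}\ll p^{9\nu/10}.
\end{equation}
Rankin--Selberg theory, with \eqref{eq:LRS} at the ramified primes, gives
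\begin{equation}\label{eq:RS}
\sum_{n\leq x}|\lambda_\pi(n)|^2\ll x.
\end{equation}
The partial $L$-function of $\pi\times\widetilde{\pi}'$ has a simple pole at $s=1$ if $\pi\simeq\pi'$. Otherwise it is holomorphic and non-zero there \cite{JS81,Sha81}. In its logarithm the higher prime powers contribute $O(1)$ for real $s\geq1$. This follows from the bound on local parameters and from Hypothesis H, which is a theorem in degree at most $4$ \cite{RS96,Kim06}. Thus, as $\sigma\to1^+$,
\begin{equation}\label{eq:orth}
\sum_p\frac{\lambda_\pi(p)\overline{\lambda_{\pi'}(p)}}{p^\sigma}=\mathbf{1}_{\pi\simeq\pi'}\log\frac1{\sigma-1}+O(1).
\end{equation}
We also use the large sieve inequality \cite[Theorem 7.13]{IK04}
\begin{equation}\label{eq:LS}
\sum_{q<2Q}\ \sums_{\chi\bmod q}\Big|\sum_{n\leq N}\alpha_n\chi(n)\Big|^2\ll(Q^2+N)\|\alpha\|^2
\end{equation}
and the orthogonality relation
\begin{equation}\label{eq:prim}
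\sums_{\chi\bmod q}\chi(n)\overline{\chi}(n')=\mathbf{1}_{(nn',q)=1}\sum_{\substack{q=uv\\ n\equiv n'\bmod u}}\varphi(u)\mu(v).
\end{equation}
In particular the left side of \eqref{eq:prim} is at most $|n-n'|$ in absolute value when $n\neq n'$.

Let $\pi$ have degree $d$ and let $\chi\in\mathcal{X}_q^\eta$ with $q>1$ and $(q,N_\pi)=1$. Then $L(s,\pi\otimes\chi)=\sum\lambda_\pi(n)\chi(n)n^{-s}$ is entire and of polynomial growth in vertical strips. It has conductor $N_\pi q^d$, and its archimedean factor depends only on $\pi$ and $\eta$. Its root number is
$$
\epsilon(\chi)=\omega_\eta(q)\chi(N_\pi)g(\chi)^d,
$$
where $|\omega_\eta(q)|=1$ and $\omega_\eta(q)$ depends only on $\pi$, $\eta$ and $q$ (see \cite{BR94,Luo05}).

The Mellin transform $\widetilde V(s)=-s^{-1}\int V'(x)x^s\,dx$ decays rapidly in vertical strips. Its only pole is at $s=0$, with residue $1$. We move the integral of $L(\frac12+s,\pi\otimes\chi)\widetilde V(s)X^s$ from $\Re s=2$ to $\Re s=-2$ and apply the functional equation. This gives, for every $X>0$,
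\begin{equation}\label{eq:AFE}
L(\tfrac12,\pi\otimes\chi)=\sum_n\frac{\lambda_\pi(n)\chi(n)}{\sqrt n}V\Big(\frac nX\Big)+\epsilon(\chi)\sum_m\frac{\overline{\lambda_\pi(m)\chi(m)}}{\sqrt m}V_\eta\Big(\frac{mX}{N_\pi q^d}\Big),
\end{equation}
where for any $\sigma>0$
\begin{equation}\label{eq:Veta}
V_\eta(y)=\frac1{2\pi i}\int_{(\sigma)}G_\eta(s)y^{-s}\,ds,\qquad G_\eta(s)=-\widetilde V(-s)\frac{L_\infty(\frac12+s,\widetilde\pi\otimes\overline\chi)}{L_\infty(\frac12-s,\pi\otimes\chi)}.
\end{equation}
The archimedean factor of a unitary cuspidal representation has no pole in $\Re s\geq\frac12$ \cite{JS81}. So for some $\sigma_0>0$ the function $G_\eta$ is holomorphic in $\Re s\geq-\sigma_0$ apart from a simple pole at $0$, and it decays rapidly in vertical strips there.

\subsection{Deduction of Theorem \ref{thm:main}}

We replace the absolute values by an admissible sequence $(c_q)$ supported on the $q\in\mathcal{Q}$ coprime to $\ell N_\pi$. Insert \eqref{eq:AFE} with $X=Q^2\LL^{1/2}$. Then detect the parity by
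$$
\mathbf{1}_{\chi(-1)=\eta}\,\overline\chi(\ell)=\tfrac12\big(\overline\chi(\ell)+\eta\overline\chi(-\ell)\big).
$$
By Proposition \ref{prop:first} with $b=\pm\ell$, the first sum in \eqref{eq:AFE} gives the main term with an error $O(Q^2\LL^{-1/5})$.

If $d\leq2$, then $V_\eta(mX/N_\pi q^d)\ll m^{-1}\LL^{-1/2}$. By \eqref{eq:RS} the dual sum then contributes $O(Q^2\LL^{-1/2})$.

Now let $d\in\{3,4\}$. Write $\mathcal{D}_M$ for the contribution of $m\sim M$ to the dual sum, and put
$$
M_0=Q^2\exp(-2(\log\LL)^2),\qquad M_1=Q^2\LL^{-1/2}.
$$
We separate $m$ from $q$ by \eqref{eq:Veta}, writing
$$
\Big(\frac{mX}{N_\pi q^d}\Big)^{-s}=\Big(\frac{N_\pi(2Q)^d}{MX}\Big)^s\Big(\frac q{2Q}\Big)^{ds}\Big(\frac Mm\Big)^s.
$$
The first factor is $\ll(M_1/M)^\sigma$ for $0<\sigma\leq1$. The second factor and $\omega_\eta(q)$ are absorbed into $c_q$. The third is absorbed into $\beta_m=\overline{\lambda_\pi(m)}m^{-1/2}(M/m)^s$, and $\|\beta\|\ll1$ by \eqref{eq:RS}. We choose $\sigma=1/\LL$ if $M\leq M_1$, so that $\int_{(\sigma)}|G_\eta(s)\,ds|\ll\log\LL$. We choose $\sigma=1$ if $M>M_1$. Proposition \ref{prop:dual} with $b_1=N_\pi$ and $b_2=\pm\ell$ gives
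\begin{equation}\label{eq:DM}
\mathcal{D}_M\ll\big(Q\sqrt{MR'}+Q^2R^{-1/4}\big)\cdot\begin{cases}\log\LL&\text{if }M\leq M_1,\\ M_1/M&\text{if }M>M_1,\end{cases}
\end{equation}
where $[R,R']$ may be either $I_1$ or $I_2$.

For the $O(\LL)$ values $M\leq M_0$ we use $I_2$. Their total is
$$
\ll Q^2\log\LL\,\Big(\exp\big(-\tfrac12(\log\LL)^2\big)+\LL\cdot\LL^{-2}\Big).
$$
For the $O((\log\LL)^2)$ values $M_0<M\leq M_1$ we use $I_1$. Their total is
$$
\ll Q^2\log\LL\,\Big(\LL^{-1/8}+(\log\LL)^2(\log\LL)^{-4}\Big).
$$
For $M>M_1$ we again use $I_1$. The bounds \eqref{eq:DM} now decrease geometrically, and their total is $\ll Q^2(\LL^{-1/8}+(\log\LL)^{-4})$. All three totals are $\ll Q^2/\log\LL$. \qed

\subsection{Deduction of Theorem \ref{thm:ind}}

For $z\in\mathbb{C}^k$ put
$$
F_z(\chi)=\sum_jz_jL(\tfrac12,\pi_j\otimes\chi),\qquad\lambda_z(p)=\sum_jz_j\lambda_{\pi_j}(p).
$$
We may assume that $\|z\|=1$. For part (1) it is enough to consider $q\sim Q$. Fix $\varepsilon>0$.

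By \eqref{eq:orth} we have $\sum_p|\lambda_z(p)|^2p^{-\sigma}=\log\frac1{\sigma-1}+O(1)$ uniformly in $z$. For fixed $\sigma>1$ this series converges uniformly in $z$, by \eqref{eq:RS}. So there is a finite set $\mathcal{P}$ of primes with
\begin{equation}\label{eq:P}
\sum_{p\in\mathcal{P}}\frac{|\lambda_z(p)|^2}p\geq2B+\frac1\varepsilon+1\qquad\text{for all }\|z\|=1.
\end{equation}
Summing over odd squarefree $q\sim Q$, we have
$$
\sum_q\frac q{\varphi^*(q)}\leq2Q\prod_{p>2}\Big(1+\frac2{p(p-2)}\Big)\ll Q,\qquad
\sum_q\sum_{p\mid q}\sum_j\frac{|\lambda_{\pi_j}(p)|^2}p\ll Q,
$$
the second bound because $\sum_p|\lambda_{\pi_j}(p)|^2p^{-2}$ converges. After discarding $O(\varepsilon Q)$ moduli we may therefore assume that
\begin{equation}\label{eq:goodq}
\varphi^*(q)\geq\varepsilon q,\qquad\sum_{p\mid q}\frac{|\lambda_z(p)|^2}p\leq\frac1\varepsilon\quad\text{for all }\|z\|=1.
\end{equation}

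Give $\mathcal{X}_q^\eta$ the uniform probability measure and let $\langle\cdot,\cdot\rangle$ be the associated inner product. By \eqref{eq:prim} we have $|\mathcal{X}_q^\eta|=\frac12\varphi^*(q)+O(1)$. For $p\in\mathcal{P}$ with $p\nmid q$ put $e_p(\chi)=\chi(p)$. By \eqref{eq:prim} again, the Gram matrix of the $e_p$ is the identity up to $O_{\mathcal{P},\varepsilon}(1/Q)$. Hence for large $Q$ every function $F$ on $\mathcal{X}_q^\eta$ satisfies
\begin{equation}\label{eq:Bessel}
\sum_{p\in\mathcal{P},\ p\nmid q}|\langle F,e_p\rangle|^2\leq2\langle F,F\rangle.
\end{equation}
Apply Theorem \ref{thm:main} to each $\pi_j$ and each $\ell\in\mathcal{P}$. After discarding $o(Q)$ further moduli, we have
$$
\langle F_z,e_p\rangle=\frac{\lambda_z(p)}{\sqrt p}+O_{\mathcal{P},\varepsilon}\big((\log\LL)^{-1/2}\big)\qquad(p\in\mathcal{P},\ p\nmid q)
$$
uniformly in $z$. Together with \eqref{eq:P}, \eqref{eq:goodq} and \eqref{eq:Bessel}, this gives $\langle F_z,F_z\rangle\geq B$ for large $Q$. Since $\varepsilon$ was arbitrary, part (1) follows.

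For part (2) we first check that each $\pi=\pi_j$ satisfies
\begin{equation}\label{eq:second}
\sum_{\substack{q\sim Q\\(q,f)=1}}\ \sum_{\chi\in\mathcal{X}_q^\eta}|L(\tfrac12,\pi\otimes\chi)|^2\ll Q^2\LL.
\end{equation}
Use \eqref{eq:AFE} with $X=Q^{d/2}\leq Q^2$, so that the argument of $V_\eta$ has size $m/X$. The first sum is acceptable by \eqref{eq:LS} and \eqref{eq:RS}. For the terms $m\leq X$ of the dual sum, move the contour in \eqref{eq:Veta} to $\Re s=-\sigma_0$. The residue and the new integrand are bounded, with $m$ and $q$ separated, so the same estimate applies. For $m\sim M$ with $m>X$ take $\sigma=1$. The $\ell^2$-norm of this part over the family is $\ll(X/M)(Q^2+M)^{1/2}$, and the sum of these norms over dyadic $M$ is $\ll Q$. This proves \eqref{eq:second}.

Now choose a prime $\ell$ with $\lambda_z(\ell)\neq0$, which exists by \eqref{eq:P}. There are $\gg Q$ moduli $q\in\mathcal{Q}$ coprime to $f\ell$, and the sum of $\varphi^*(q)$ over them is $\gg Q^2$ by the bound for $\sum q/\varphi^*(q)$ above. Theorem \ref{thm:main} gives
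$$
\Big|\sum_{\substack{q\in\mathcal{Q}\\(q,f\ell)=1}}\ \sum_{\chi\in\mathcal{X}_q^\eta}\overline\chi(\ell)F_z(\chi)\Big|\gg Q^2.
$$
Part (2) follows from this, \eqref{eq:second} and the Cauchy--Schwarz inequality. \qed

\subsection{Deduction of Theorem \ref{thm:det}}

Enlarge $f$ so that it is divisible by $2N_{\pi_1}N_{\pi_2}$. The squarefree integers coprime to $f$ have positive density. If $\pi_1\not\simeq\pi_2$, then Theorem \ref{thm:ind}(1) with $z=(1,-\kappa)$ and $B$ large contradicts the hypothesis. So $\pi_1\simeq\pi_2$, and $(1-\kappa)L(\frac12,\pi_1\otimes\chi)$ is bounded. Theorem \ref{thm:ind}(1) with $k=1$ then forces $\kappa=1$. \qed

\section{Proposition \ref{prop:dual}: A large sieve with Gauss sums}

For an odd prime $r$ define
$$
k_r(m)=\sums_{\chi\bmod r}g(\chi)^d\,\overline\chi(m).
$$
This is the only complete exponential sum that we need to estimate.

\begin{lemma}\label{le:corr}
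Let $d\geq2$ and let $y,y'$ be coprime to $r$. Write
$$
k_r(ym)\overline{k_r(y'm)}=\sum_{j\bmod r}C_{y,y'}(j)\,e\Big(\frac{jm}r\Big).
$$
Then $|C_{y,y'}(0)|\leq r$, and $C_{y,y'}(j)\ll_d\sqrt r$ for $j\not\equiv0\pmod r$.
\end{lemma}

\begin{proof}
By orthogonality, $\sum_{m\bmod r}|k_r(m)|^2=(r-1)(r-2)$. The first bound follows by Cauchy--Schwarz.

We have $k_r(m)=0$ if $r\mid m$. Otherwise, adding and subtracting the principal character gives
$$
k_r(m)=\frac{r-1}{\sqrt r}\Kl_d(m)-\frac{(-1)^d}{r^{d/2}},\qquad\Kl_d(m)=r^{-\frac{d-1}2}\sum_{x_1\cdots x_d\equiv m\bmod r}e\Big(\frac{x_1+\dots+x_d}r\Big).
$$
Since $|\Kl_d(m)|\leq d$ by Deligne's bound, it suffices to show that
\begin{equation}\label{eq:Katz}
\Big|\sums_{m\bmod r}\Kl_d(ym)\overline{\Kl_d(y'm)}\,e\Big(-\frac{jm}r\Big)\Big|\leq d^2\sqrt r\qquad(r\nmid j).
\end{equation}
This is well known, and we recall the argument. By \cite[Theorem 4.1.1]{Kat88}, $\Kl_d$ is up to sign the trace function of a lisse sheaf of rank $d$ on $\mathbb{G}_m$. This sheaf is pure of weight $0$ and tame at $0$, and all its breaks at $\infty$ equal $1/d$. So $\Kl_d(ym)\overline{\Kl_d(y'm)}$ is the trace function of a sheaf of rank $d^2$ and weight $0$ that is tame at $0$ and has breaks at most $1/d<1$ at $\infty$. After tensoring with the Artin--Schreier sheaf of $e(-jm/r)$, all breaks at $\infty$ equal $1$. Hence $H^0_c=H^2_c=0$, and the Euler--Poincar\'e formula gives $\dim H^1_c=d^2$. Now \eqref{eq:Katz} follows from \cite{Del80}.
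\end{proof}

\begin{lemma}\label{le:LS}
Let $d\geq2$ and $M,S\geq1$. Let $\xi$ run over the reduced fractions modulo $1$ whose denominator is at most $S$ and coprime to $r$. For each $\xi$ let $z_\xi\in\mathbb{C}$, and let $y_\xi$ be an integer coprime to $r$. Then
$$
\sum_{m\sim M}\Big|\sum_\xi z_\xi k_r(y_\xi m)e(\xi m)\Big|^2\ll_d\big(rM+r^{3/2}S^2\big)\sum_\xi|z_\xi|^2.
$$
\end{lemma}

\begin{remark}
Expanding $k_r$ in additive characters and applying the ordinary large sieve gives the constant $rM+r^2S^2$. The lemma saves $\sqrt r$ in the second term.
\end{remark}

\begin{proof}
Put $T(\theta)=\sum_mW(m/M)e(\theta m)$. By Poisson summation, $T(\theta)\ll M(1+M\|\theta\|)^{-2}$, where $\|\theta\|$ is the distance to the nearest integer. Suppose that the points $0,\theta_1,\theta_2,\dots$ are $\varrho$-spaced modulo $1$. Then
\begin{equation}\label{eq:spaced}
\sum_i|T(\theta_i)|\ll\sum_{i\geq1}\frac M{(1+iM\varrho)^2}\ll\frac1\varrho.
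\end{equation}
We insert the weight $W(m/M)$ and open the square. By Lemma \ref{le:corr} the sum to be estimated is
$$
\ll\sum_{\xi,\xi'}|z_\xi z_{\xi'}|\Big(r|T(\xi-\xi')|+\sqrt r\sum_{j=1}^{r-1}\Big|T\Big(\xi-\xi'+\frac jr\Big)\Big|\Big).
$$
The bracket is symmetric in $\xi$ and $\xi'$. It is therefore enough to bound its sum over $\xi'$ for fixed $\xi$.

The points $\xi-\xi'$ are $S^{-2}$-spaced and include $0$. By \eqref{eq:spaced} the first term contributes $\ll r(M+S^2)$.

Since the denominators are coprime to $r$, the points $\xi-\xi'+j/r$ are distinct modulo $1$ as $\xi'$ and $j\bmod r$ vary. They are thus $(rS^2)^{-1}$-spaced, and the point $0$ occurs for $(\xi',j)=(\xi,0)$. This pair is absent from the second term, which therefore contributes $\ll\sqrt r\cdot rS^2$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:dual}]
We sort the moduli according to their least prime factor $r$ in $[R,R']$. Fix $r$ and write $q=rs$, so that $(r,s)=1$ and $s\leq S:=2Q/r$. The primitive characters modulo $q$ are the products $\chi_1\chi_2$ of primitive characters modulo $r$ and $s$, and $g(\chi_1\chi_2)=\chi_1(s)\chi_2(r)g(\chi_1)g(\chi_2)$. Hence
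$$
\sums_{\chi\bmod rs}g(\chi)^d\chi(b_1)\overline\chi(b_2m)=k_r(y_sm)\psi_s(m),
$$
where $y_s\equiv b_2\overline{b_1s^d}\pmod r$ and
$$
\psi_s(m)=\sums_{\chi_2\bmod s}g(\chi_2)^d\chi_2(b_1r^d)\overline{\chi_2}(b_2m).
$$
A primitive character modulo $s$ is a linear combination of the functions $e(xm/s)$ with $(x,s)=1$. So we may write
$$
\psi_s(m)=\sums_{x\bmod s}\widehat\psi_s(x)e\Big(\frac{xm}s\Big),\qquad\sums_{x\bmod s}|\widehat\psi_s(x)|^2=\frac1s\sum_{m\bmod s}|\psi_s(m)|^2=\frac{\varphi(s)\varphi^*(s)}s\leq s.
$$
Put $z_{x/s}=c_{rs}\widehat\psi_s(x)$ and $y_{x/s}=y_s$ for the moduli $rs$ assigned to $r$. For all other fractions put $z_\xi=0$ and $y_\xi=1$. Then $\sum|z_\xi|^2\leq S^2$. By Cauchy--Schwarz in $m$ and Lemma \ref{le:LS}, the moduli assigned to $r$ contribute
$$
\ll\|\beta\|\,S\big(rM+r^{3/2}S^2\big)^{1/2}\ll\|\beta\|\big(Q\sqrt M\,r^{-1/2}+Q^2r^{-5/4}\big).
$$
Summing over $R\leq r\leq R'$ completes the proof.
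\end{proof}

\section{Outline and deduction of Proposition \ref{prop:first}}

For the rest of the paper $b$ and $(c_q)$ are as in Proposition \ref{prop:first}. We put
$$
\Delta(n)=\sum_qc_q\sums_{\chi\bmod q}\chi(n)\overline\chi(b),\qquad\delta=\frac1{2000},\qquad Y=\LL^{20}.
$$
We have $\Delta(b)=\sum_qc_q\varphi^*(q)$. For $n\neq b$, \eqref{eq:prim} gives
\begin{equation}\label{eq:triv}
|\Delta(n)|\leq\sum_{u\mid n-b}\varphi(u)\frac{2Q}u\leq2Q\,\tau(|n-b|).
\end{equation}

Given $n>Y$, list the prime powers exactly dividing $n$ in increasing order of the primes. Multiply them together in this order until the product first exceeds $Y$, and call this product $a(n)$. We say that $n$ is \emph{regular} if $n>Y$ and $a(n)\leq Q^\delta$, and \emph{irregular} otherwise. The irregular integers include the large primes. We obtain no cancellation from them beyond the large sieve, but they carry little mass.

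\begin{proposition}\label{prop:irr}
For $Q\leq x\leq Q^3$,
$$
\sum_{\substack{n\leq x\\ n\text{ irregular}}}|\lambda_\pi(n)|^2\ll\frac{x\log\LL}{\LL}.
$$
\end{proposition}

The regular integers give rise to bilinear forms, which we can bound for arbitrary coefficients.

\begin{proposition}\label{prop:bil}
Let $|b|<A\leq Q^\delta$ and $1\leq M\leq Q^3$. Then for all complex $\alpha_a,\beta_m$,
$$
\sum_{a\sim A}\sum_{m\sim M}\alpha_a\beta_m\Delta(am)\ll\|\alpha\|\,\|\beta\|\big(Q\sqrt M\,\LL^{3/2}+Q^{2-\delta}\big).
$$
\end{proposition}

\begin{proof}[Deduction of Proposition \ref{prop:first}]
The sum to be evaluated is $\sum_n\lambda_\pi(n)n^{-1/2}V(n/X)\Delta(n)$. If $b>0$, the term $n=b$ is the main term. We bound the remaining terms in three groups. Put $N_0=Q^2\LL^{-6}$.

\emph{Irregular $n\leq N_0$ with $n\neq b$.} By \eqref{eq:triv}, \eqref{eq:RS} and Cauchy--Schwarz, these contribute
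$$
\ll Q\,\LL^{1/2}(N_0\LL^3)^{1/2}=Q^2\LL^{-1}.
$$

\emph{Irregular $n$ with $N_0<n\leq2X$.} This range is covered by $O(\log\LL)$ dyadic intervals. By Proposition \ref{prop:irr}, the sum of $|\lambda_\pi(n)|^2/n$ over these $n$ is $\ll(\log\LL)^2/\LL$. Cauchy--Schwarz over the $O(Q^2)$ characters and \eqref{eq:LS} bound their contribution by
$$
\ll Q\sqrt X\,\frac{\log\LL}{\LL^{1/2}}=Q^2\LL^{-1/4}\log\LL.
$$

\emph{Regular $n$.} Let $\mathcal{A}$ be the set of integers $a\in(Y,Q^\delta]$ such that $a/p^\nu\leq Y$, where $p=P^+(a)$ and $p^\nu\,\|\,a$. The regular integers are exactly the products $am$ with $a\in\mathcal{A}$ and $P^+(a)<P^-(m)$. This representation is unique, and $\lambda_\pi(am)=\lambda_\pi(a)\lambda_\pi(m)$.

We split into $O(\LL^2)$ blocks $a\sim A$, $m\sim M$ with $Y/2<A\leq Q^\delta$ and $AM\leq2X$. In each block we write $V(am/X)$ as a Mellin integral on $\Re s=1/\LL$, at the cost of a factor $O(\log\LL)$. With $J=\lfloor Q^\delta\rfloor+1$ we have
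$$
\mathbf{1}_{P^+(a)<P^-(m)}=\int_0^1e\big(\theta\min(P^-(m),J)-\theta P^+(a)\big)\sum_{j=1}^Je(-j\theta)\,d\theta.
$$
This separates the remaining condition at the cost of a factor $O(\LL)$. We are left with bilinear forms in which $\|\alpha\|,\|\beta\|\ll1$, by \eqref{eq:RS}. By Proposition \ref{prop:bil} the regular integers contribute
$$
\ll\LL^4\big(Q\sqrt{X/Y}\,\LL^{3/2}+Q^{2-\delta}\big)\ll Q^2\LL^{-1}.
$$

Each of the three bounds is $\ll Q^2\LL^{-1/5}$.
\end{proof}

\section{Proposition \ref{prop:irr}: The irregular integers}

Put $Z=Q^{\delta/40}$. We need an upper bound of sieve type for the Hecke eigenvalues. Bounds of this kind are in \cite{ST19}. For fixed $\pi$, the classical argument of Hall and Halberstam--Richert \cite{HR79} suffices.

\begin{lemma}\label{le:rough}
For $Q^{1/2}\leq x\leq Q^3$,
$$
\sum_{\substack{n\leq x\\P^-(n)>Z}}|\lambda_\pi(n)|^2\ll\frac x\LL.
$$
\end{lemma}

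\begin{proof}
Let $\sum\rho(n)n^{-s}$ be the Rankin--Selberg $L$-function of $\pi\times\widetilde\pi$ with the ramified factors removed. Let $\sum\Lambda_\rho(n)n^{-s}$ be minus its logarithmic derivative. Then $\Lambda_\rho\geq0$ and $\rho(n)\log n=\sum_{n=hm}\Lambda_\rho(h)\rho(m)$. Cauchy's identity for Schur polynomials gives $|\lambda_\pi(n)|^2\leq\rho(n)$ for $(n,N_\pi)=1$.

This $L$-function has a simple pole at $s=1$, and no other pole and no zero on $\Re s=1$ \cite{JS81,Sha81}. The Wiener--Ikehara theorem therefore gives $\sum_{h\leq y}\Lambda_\rho(h)\ll y$ for $y\geq1$. Consequently
$$
\log Z\sum_{\substack{1<n\leq x\\P^-(n)>Z}}\rho(n)\leq\sum_{\substack{m\leq x\\P^-(m)>Z}}\rho(m)\sum_{h\leq x/m}\Lambda_\rho(h)\ll x\sum_{\substack{m\leq x\\P^-(m)>Z}}\frac{\rho(m)}m.
$$
By positivity, the last sum is at most
$$
\exp\Big(\sum_{Z<h\leq x}\frac{\Lambda_\rho(h)}{h\log h}\Big).
$$
This is $O(1)$ by partial summation, because $\log x\ll\log Z$. Since $Z>N_\pi$ for large $Q$, the lemma follows.
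\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:irr}]
The integers $n\leq Y$ contribute $O(Y)$. Let $n>Y$ be irregular. Write $a(n)=a'p^\nu$, where $p^\nu$ is the last prime power in the product. Then $a'\leq Y$ and $p^\nu>Q^\delta/Y\geq Q^{\delta/2}$.

If $p>Z$, then $n=a'n'$ with $(a',n')=1$ and $P^-(n')>Z$. By Lemma \ref{le:rough} and \eqref{eq:RS}, these $n$ contribute
$$
\ll\sum_{a'\leq Y}|\lambda_\pi(a')|^2\frac x{a'\LL}\ll\frac{x\log\LL}\LL.
$$
If $p\leq Z$, we use $p^\nu\,\|\,n$. By \eqref{eq:RS} and \eqref{eq:LRS}, these $n$ contribute
\[
\ll x\sum_{p\leq Z}\ \sum_{p^\nu>Q^{\delta/2}}p^{-\nu/10}\ll xZQ^{-\delta/20}=xQ^{-\delta/40}.\qedhere
\]
\end{proof}

\section{Proposition \ref{prop:bil}: The bilinear form}

We use the following theorem of Duke, Friedlander and Iwaniec \cite[Theorem 2]{DFI97}.

\begin{lemma}\label{le:DFI}
For any integer $j\neq0$, any complex $\alpha_m,\beta_n$ and any $\varepsilon>0$,
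$$
\sum_{\substack{m\sim M,\ n\sim N\\(m,n)=1}}\alpha_m\beta_n\,e\Big(\frac{j\overline m}n\Big)\ll_\varepsilon\|\alpha\|\,\|\beta\|\,(|j|+MN)^{3/8}(M+N)^{11/48+\varepsilon}.
$$
\end{lemma}

It yields a power saving in the correlations of $\Delta$ along two different dilations.

\begin{lemma}\label{le:disp}
Let $a_1\neq a_2$ be integers in $(|b|,2Q^\delta]$ and let $Q\leq M\leq Q^3$. Then
$$
\mathcal{S}(a_1,a_2):=\sum_mW\Big(\frac mM\Big)\Delta(a_1m)\overline{\Delta(a_2m)}\ll MQ^{1+\delta}+Q^{4-3\delta}.
$$
\end{lemma}

\begin{proof}
If $M\leq Q^{2-4\delta}$, the claim follows from \eqref{eq:triv} and the divisor bound. So assume that $M>Q^{2-4\delta}$.

\subsection{The mean value}
The function $m\mapsto\Delta(a_1m)\overline{\Delta(a_2m)}$ is periodic. Distinct primitive characters are orthogonal, so its mean value is
$$
\mathfrak{m}=\sum_q|c_q|^2\frac{\varphi(q)}q\sums_{\chi\bmod q}\chi(a_1)\overline\chi(a_2)\ll Q|a_1-a_2|\ll Q^{1+\delta}.
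$$
It remains to prove that $E:=\mathcal{S}(a_1,a_2)-\mathfrak{m}M\widehat W(0)$ is $\ll Q^{4-3\delta}$.

\subsection{Expansion into congruences}
Apply \eqref{eq:prim} with $n=a_im$ and $n'=b$. Since $(b,q)=1$, the congruence modulo $u$ already implies $(a_im,u)=1$. We detect $(m,v)=1$ by M\"obius inversion and obtain
$$
\Delta(a_im)=\sum_{u,w}\gamma_i(u,w)\,\mathbf{1}_{w\mid m}\,\mathbf{1}_{a_im\equiv b\bmod u},
$$
where
$$
\gamma_i(u,w)=\mathbf{1}_{(u,a_i)=1}\,\varphi(u)\mu(w)\sum_{\substack{v\equiv0\bmod w\\(v,a_i)=1}}\mu(v)c_{uv}.
$$
We have $|\gamma_i(u,w)|\leq2Q/w$. Moreover $\gamma_i(u,w)=0$ unless $uw$ is squarefree, $uw<2Q$ and $(u,a_i)=1$.

The system
\begin{equation}\label{eq:system}
w_i\mid m,\qquad a_im\equiv b\pmod{u_i}\qquad(i=1,2)
\end{equation}
is either insoluble or defines a single class $m_0$ modulo $D=[u_1w_1,u_2w_2]\leq4Q^2$. Put $\mathcal{R}=0$ in the first case, and
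$$
\mathcal{R}=\sum_{m\equiv m_0\bmod D}W\Big(\frac mM\Big)-\frac MD\widehat W(0)
$$
in the second. Then
$$
E=\sum_{u_1,w_1,u_2,w_2}\gamma_1(u_1,w_1)\overline{\gamma_2(u_2,w_2)}\,\mathcal{R}.
$$
Since $W$ has bounded variation, $\mathcal{R}\ll1$.

Put $F=Q^{3\delta}$. We have $\sum_u|\gamma_i(u,w)|\ll Q^2/w^2$, so the terms with $\max(w_1,w_2)>F$ contribute $\ll Q^4/F$. For given $w_1,w_2$ there are $\ll Q^2/(w_1w_2F)$ pairs $u_1,u_2$ with $(u_1,u_2)>F$. These terms also contribute $\ll Q^4/F$ in total.

In the remaining terms put
$$
g=(u_1,u_2),\qquad K=a_1a_2w_1w_2g\leq4Q^{11\delta},\qquad g_i=(u_i,K),\qquad u_i=g_it_i.
$$
We fix $w_1,w_2,g,g_1,g_2$. As $g_1$ and $g_2$ divide $K$, there are $\ll Q^{9\delta+\varepsilon}$ choices. Because $u_1$ and $u_2$ are squarefree, $t_1$ and $t_2$ then range over the integers up to $2Q$ subject to
$$
(t_1t_2,K)=1,\qquad(t_1,t_2)=1,
$$
with weights $\gamma_1(g_1t_1,w_1)$ and $\overline{\gamma_2(g_2t_2,w_2)}$.

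The conditions $w_i\mid m$ and $a_im\equiv b\pmod{g_i}$ do not involve $t_1$ or $t_2$. We may assume that they are compatible. They then define a class $x$ modulo $k=[g_1w_1,g_2w_2]$, and $k\mid K$. The system \eqref{eq:system} becomes
$$
m\equiv x\pmod k,\qquad a_1m\equiv b\pmod{t_1},\qquad a_2m\equiv b\pmod{t_2},
$$
with pairwise coprime moduli, and $D=kt_1t_2$.

\subsection{Poisson summation and reciprocity}
By Poisson summation,
$$
\mathcal{R}=\frac MD\sum_{h\neq0}\widehat W\Big(\frac{hM}D\Big)e\Big(\frac{hm_0}D\Big).
$$
Since $D/M\leq4Q^{4\delta}$, the terms with $|h|>Q^{5\delta}$ contribute $O(Q^{-10})$ to $\mathcal{R}$ and may be dropped.

Put $U=a_1a_2k\ll Q^{13\delta}$, which is coprime to $t_1t_2$. Below, a bar denotes the inverse modulo the denominator of the fraction in which it appears. By the Chinese remainder theorem,
$$
\frac{m_0}D\equiv\frac{xa_1a_2\overline{t_1t_2}}U+\frac{ba_2\overline{Ut_2}}{t_1}+\frac{ba_1\overline{Ut_1}}{t_2}\pmod1.
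$$
We eliminate the last fraction using
$$
\frac{\overline{t_1t_2}}U+\frac{\overline{Ut_2}}{t_1}+\frac{\overline{Ut_1}}{t_2}\equiv\frac1{Ut_1t_2}\pmod1.
$$
This gives
\begin{equation}\label{eq:phase}
\frac{m_0}D\equiv b(a_2-a_1)\frac{\overline{Ut_2}}{t_1}+a_1(xa_2-b)\frac{\overline{t_1t_2}}U+\frac b{a_2D}\pmod1.
\end{equation}

The third term of \eqref{eq:phase} is combined with the weight by writing
$$
\frac MD\widehat W\Big(\frac{hM}D\Big)e\Big(\frac{hb}{a_2D}\Big)=\frac1h\Phi\Big(\frac{hM}{kt_1t_2}\Big),\qquad\Phi(y)=y\,\widehat W(y)\,e\Big(\frac{by}{a_2M}\Big).
$$
The functions $\xi\mapsto\Phi(\pm\exp\xi)$ lie in a fixed bounded subset of the Schwartz space. Hence for $y>0$ we have $\Phi(\pm y)=\int\phi_\pm(\theta)y^{i\theta}\,d\theta$ with $\int|\phi_\pm|\ll1$. This separates $t_1$ from $t_2$ in the weight. The sum of $1/|h|$ costs a factor $O(\LL)$.

Next we fix the class of $t_1$ modulo $U$, at the cost of a factor $U$. The second term of \eqref{eq:phase} then depends on $t_2$ alone. We are left with sums
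$$
\sum_{\substack{t_1,t_2\leq2Q\\(t_1,Ut_2)=1}}\alpha'(t_1)\beta'(t_2)\,e\Big(\frac{j\,\overline{Ut_2}}{t_1}\Big),\qquad j=hb(a_2-a_1),
$$
where $|\alpha'|,|\beta'|\leq2Q$ and $0<|j|\ll Q^{6\delta}$. We split the variables $Ut_2$ and $t_1$ dyadically and apply Lemma \ref{le:DFI}. Each such sum is
$$
\ll Q^3(UQ^2)^{3/8}(UQ)^{11/48+\varepsilon}\ll UQ^{4-1/48+\varepsilon}.
$$
Collecting the losses, we find
$$
E\ll Q^{4-3\delta}+Q^{9\delta}\cdot Q^{26\delta}\cdot Q^{4-1/48+\varepsilon}\ll Q^{4-3\delta},
$$
since $38\delta<1/48$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:bil}]
If $M<Q$, then by \eqref{eq:triv} the sum is
$$
\ll\|\alpha\|\,\|\beta\|\,Q^{1+\varepsilon}\sqrt{AM}\ll\|\alpha\|\,\|\beta\|\,Q^{2-\delta}.
$$
Let $M\geq Q$. By Cauchy--Schwarz in $m$, the square of the absolute value of the sum is at most
$$
\|\beta\|^2\sum_{a_1,a_2\sim A}|\alpha_{a_1}\alpha_{a_2}|\,|\mathcal{S}(a_1,a_2)|,
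$$
where $\mathcal{S}(a,a)$ is defined by the same formula as in Lemma \ref{le:disp}.

Shiu's theorem \cite{Shi80} shows that the sum of $\tau(n)^2$ over $n\leq y$ in a reduced class modulo $a\leq y^{1/2}$ is $\ll(y/a)(\log y)^3$. We apply it after extracting the bounded factor $(a,b)$ from $am-b$. With \eqref{eq:triv} this gives
$$
\mathcal{S}(a,a)\ll Q^2\sum_{m\leq3M}\tau(am-b)^2\ll MQ^2\LL^3.
$$
For $a_1\neq a_2$ we use Lemma \ref{le:disp}. The double sum over $a_1,a_2$ is therefore
$$
\ll\|\alpha\|^2\Big(MQ^2\LL^3+A\big(MQ^{1+\delta}+Q^{4-3\delta}\big)\Big)\ll\|\alpha\|^2\big(MQ^2\LL^3+Q^{4-2\delta}\big).
$$
Taking square roots completes the proof.
\end{proof}

\end{document}
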